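\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\mt}{\widetilde M}
\newcommand{\Fs}{\mathcal F^s}
\newcommand{\Fu}{\mathcal F^u}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\bu}{\mathbf u}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\diag}{diag}

\title[Absolute partial hyperbolicity up to deformation]{Absolute partial hyperbolicity up to deformation in dimension three}
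\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fenley and Potrie proved that every partially hyperbolic diffeomorphism of a closed hyperbolic 3-manifold is a collapsed Anosov flow. We show that, for absolutely partially hyperbolic diffeomorphisms, the Anosov flow and the self orbit equivalence given by their theorem form a complete invariant of deformation. No iterate or finite cover is taken, and neither orientability nor recurrence is assumed. The deformations are constructed for all absolutely partially hyperbolic strong collapsed Anosov flows associated with a smooth Anosov flow, in any closed 3-manifold.
\end{abstract}

\maketitle

\section{Introduction}

A $C^1$ diffeomorphism $f$ of a closed connected 3-manifold $M$ is \emph{absolutely partially hyperbolic} if $Df$ preserves a splitting $TM=E^s\oplus E^c\oplus E^u$ into continuous line bundles such that, for some Riemannian metric and some constants $\lambda_1<1<\lambda_2$, all unit vectors $v^\sigma\in E^\sigma$ satisfy
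\[
\|Df\,v^s\|<\lambda_1<\|Df\,v^c\|<\lambda_2<\|Df\,v^u\|.
\]
Allowing $\lambda_1,\lambda_2$ to depend on the point gives the wider class of (pointwise) partially hyperbolic diffeomorphisms. We say that $f$ \emph{deforms} to $g$ if they are joined by a $C^1$-continuous path of absolutely partially hyperbolic diffeomorphisms.

Fenley and Potrie \cite{FP1} proved that a partially hyperbolic diffeomorphism of a closed hyperbolic 3-manifold is a collapsed Anosov flow. This attaches to it an Anosov flow and a symmetry of that flow. Their theorem describes the center curves and the way they are permuted. It leaves open how two diffeomorphisms with the same description are related. We show that in the absolute case one deforms to the other.

\subsection{Collapsed Anosov flows and their models}

A \emph{self orbit equivalence} of a flow $\phi$ is a homeomorphism $\beta$ permuting its oriented orbits. It is \emph{trivial} if $\beta(z)=\phi_{r(z)}(z)$ with $r$ continuous. We write $[\beta]$ for the class of $\beta$ modulo trivial ones.

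Following \cite{BFP}, $f$ is a \emph{strong collapsed Anosov flow} if there are a topological Anosov flow $\phi$, a self orbit equivalence $\beta$ and a continuous map $h$ homotopic to the identity with $f\circ h=h\circ\beta$. The map $h$ must send orbits to regular curves tangent to $E^c$, and weak stable and weak unstable leaves to $C^1$ surfaces tangent to $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. It may merge orbits of a weak leaf, but it respects their transverse order.

\begin{defi}
Suppose in addition that a homeomorphism homotopic to the identity takes the oriented orbits of this flow to those of a smooth Anosov flow. Transport $\beta$ and $h$ by it, and call the smooth flow $\phi$ again. The pair $(\phi,[\beta])$ is a \emph{model} of $f$.
\end{defi}

By Shannon's theorem \cite{Sh}, a model exists whenever the topological flow is transitive.

\subsection{Statements}

\begin{thmintro}\label{A}
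Let $f$ and $g$ be absolutely partially hyperbolic diffeomorphisms of a closed hyperbolic 3-manifold. Each of them has a model, and $f$ deforms to $g$ if and only if they have a model in common.
\end{thmintro}

The existence of models is the theorem of \cite{FP1}, and their invariance under deformation comes from \cite{BFP,FP1}. The new part is the construction of the deformation. It does not use the topology of $M$.

\begin{thmintro}\label{B}
If two absolutely partially hyperbolic diffeomorphisms of a closed 3-manifold have a common model, then one deforms to the other.
\end{thmintro}

Models also exist on Seifert manifolds over a hyperbolic orientable base when the action on the base is pseudo-Anosov \cite[Theorem C]{FP1}. They exist for chain transitive diffeomorphisms whenever $\pi_1(M)$ has exponential growth \cite[Theorem A]{FP2}. Theorem \ref{B} therefore applies to the absolutely partially hyperbolic members of both families. It also gives smooth normal forms.

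\begin{corintro}\label{C}
Let $f$ be an absolutely partially hyperbolic diffeomorphism of a closed hyperbolic 3-manifold $M$, with model $(\phi,[\beta])$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $\beta$ is trivial, as happens for discretized Anosov flows, then $f$ deforms to the time one map $\phi_1$. In particular $f$ deforms to $f^n$ for every $n\ge1$.
\item If $M$ and the weak foliations of $\phi$ are orientable, then there is a smooth diffeomorphism $k$ such that $f$ deforms to $\phi_t\circ k\circ\phi_t$ for all large $t$.
\end{enumerate}
\end{corintro}

The theorem of \cite{FP1} covers the pointwise definition, while our conclusion is proved only for the absolute one. See \S\ref{s.further}.

\subsection{Idea of proof}

We slide $f$ forward along the center until its behavior is dominated by the flow. There is no smooth flow to compose with: center holonomies need not be Lipschitz, and center curves may merge. So we slide the homeomorphism $\beta$ instead, and rebuild a smooth manifold and a diffeomorphism for each value of the parameter.

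\begin{enumerate}[label=(\roman*)]
\item A \emph{coarse system} is a self orbit equivalence together with approximate coordinates in which it looks diagonal and partially hyperbolic at scale one. Each coarse system determines an absolutely partially hyperbolic diffeomorphism up to conjugacy and deformation. This class is constant along paths (\S\ref{s.coarse}).
\item A suitable path of forward slides of $\beta$ consists of coarse systems, with bounds independent of the length of the slide. The first of them gives back $f$ (\S\ref{s.slide}).
\item After a long slide, the coordinates coming from $f$ can be traded for those of the flow. The systems obtained from $f$ and $g$ are then joined by linear interpolation (\S\ref{s.anosov}).
\end{enumerate}
The theorems are deduced in \S\ref{s.proofs}.

\subsection{Context and dependence on previous works}

The topological classification was extended beyond hyperbolic manifolds in \cite{FP2}, where a version without chain transitivity is also announced. Barthelm\'e, Fenley and Potrie \cite{BFP} proved that the flow and the self orbit equivalence persist along partially hyperbolic paths. Theorem \ref{B} is a converse to this. Diffeomorphisms of the form $\phi_t\circ k\circ\phi_t$ were studied in \cite{BGHP}. The appendix to \cite{BM} shows that they realize every model in the orientable case. Corollary \ref{C} says that, up to deformation, there are no other absolute examples in that case. Connectedness results in uniformly hyperbolic settings appear in \cite{FG} and \cite{GS}.

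The proof of Theorem \ref{B} uses the basic properties of $h$ from \cite{BFP}, the manifold reconstruction theorem of \cite{FIKLN}, and the Riemannian center of mass \cite{Ka}. The weighted sums in \S\ref{s.slide} are a variant of Mather's adapted norms and of Fathi's metrics for expansive maps \cite{Fa}. Lemma \ref{l.back} is close in spirit to \cite[Lemma 9.2]{FP1}.

\section{Preliminaries}\label{s.prelim}

Fix an absolutely partially hyperbolic $f$ with a model $(\phi,[\beta])$. We work in the universal cover $\mt$ and keep the same letters for lifts. The lift of $h$ commutes with deck transformations, and $fh=h\beta$. The letter $K$ denotes a constant that may change from line to line.

\subsection{Anosov flows}

Let $\Fs,\Fu$ be the lifted weak foliations of $\phi$. They are of class $C^1$. Leaves of $\Fs$ are denoted by $L$ and leaves of $\Fu$ by $F$. Each nonempty $L\cap F$ is a single orbit, and neither foliation has closed transversals \cite{Ba,Fe}. Coorient both foliations. Positive transversals then define a strict partial order $<$ on each leaf space.

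Deck transformations and $\beta$ may reverse coorientations. A signed stable or unstable quantity is called \emph{equivariant} if deck transformations change it only by the corresponding sign. After applying $\beta^j$ we always measure signs with the coorientations transported by $\beta^j$.

If $L$ meets $\Fu(z)$, let $\bu(z,L)$ be the signed length of the strong unstable arc of $\phi$ from $z$ to $L$. Define $\bs(z,F)$ symmetrically. Put
\[
\cP=\{(z,z'):\ \Fu(z)\cap\Fs(z')\ne\emptyset,\ \ \Fs(z)\cap\Fu(z')\neq\emptyset\}.
\]
On this open set we abbreviate $\bu(z,\Fs(z'))$ to $\bu(z,z')$, and likewise for other functions of a point and a leaf. We use the following standard facts and their stable counterparts.

\begin{enumerate}[label=(A\arabic*)]
\item For $r\ge0$ one has $|\bu(\phi_{-r}z,L)|\le Ke^{-r/K}|\bu(z,L)|$. By compactness of $M$, $\bu(z,L)$ is bounded (respectively small) if and only if $\bu(\beta z,\beta L)$ is, uniformly.
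\item As the mutual distances of $z,z',z''$ tend to zero,
\[
\bu(z,z'')=\bu(z,z')+\bu(z',z'')+o\big(|\bu(z,z')|+|\bu(z,z'')|\big).
\]
\item If $z'$ is close to $z$ and $\bu(\phi_rz,\Fs(z'))$ is small, then $\phi_rz'$ is close to $\phi_rz$, uniformly in $r\ge0$.
\end{enumerate}
Fact (A2) expresses the $C^1$ regularity of $\Fs$. For (A3), compare both orbits with the orbit $\Fu(z)\cap\Fs(z')$.

Let $\cR\subset\mt\times\mt$ be the set of pairs lying on one orbit, and set $\bt(z,\phi_tz)=t$. An orbit in $\mt$ crosses a small flow box at most once. So (A3) implies that $\bt$ is uniformly continuous on $\cR$.

\subsection{The collapsing map}

We use the following consequences of the definition of a strong collapsed Anosov flow and of \cite[Theorem B]{BFP}, by which $h$ identifies the orbit space with the center leaf space.

\begin{enumerate}[label=(H\arabic*)]
\item The bundle $E^c$ is oriented, and $h$ maps each orbit in $\mt$ homeomorphically onto a positively oriented center curve. The sets $h(L)$ and $h(F)$ are properly embedded $C^1$ planes tangent to $E^{cs}$ and $E^{cu}$.
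\item Let $J$ be a strong unstable leaf of $f$. The leaves $L$ such that $h(L)$ meets $J$ form an open interval. The intersection is one point, which depends continuously and monotonically on $L$ and runs through all of $J$. The symmetric statement holds for strong stable leaves.
\item $h(L)\cap h(F)=h(L\cap F)$.
\end{enumerate}
By (H2), a strong leaf of $f$ crosses a small box at most once. Hence strong arcs of bounded diameter in $\mt$ have bounded length.

By absolute partial hyperbolicity we can choose numbers $1<\mu_\pm<\Lambda_\pm<\nu_\pm$ and $\eta>0$, and a smooth 1-form $\omega$ positive on $E^c$, with the following property. If $e_c\in E^c$ satisfies $\omega(e_c)=1$ and $Df\,e_c=\lambda_fe_c$, then
\begin{equation}\label{e.rates}
\|Df|_{E^s}\|\le\nu_-^{-1},\qquad e^{2\eta}\mu_-^{-1}\le\lambda_f\le e^{-2\eta}\mu_+,\qquad \|Df|_{E^u}\|\ge\nu_+ .
\end{equation}

Let $\psi$ be the continuous reparametrization of $\phi$ for which $\frac{d}{dr}h(\psi_rz)=e_c$. We may assume that $\frac d{dr}\bt(z,\psi_rz)$ exists, is continuous, and lies in $(e^{-\eta/2},e^{\eta/2})$. Indeed, write $\phi_t z=\psi_{m(z,t)}z$ and put $k(z)=\psi_{\int_0^1m(z,t)dt}(z)$. Then $k$ is a trivial self orbit equivalence, and $hk$ has the continuous positive speed $m(\cdot,1)$ along $\phi$. Replace $h$ and $\beta$ by $hk$ and $k^{-1}\beta k$. A smooth time change of $\phi$ then brings the speed as close to $1$ as required. In $\psi$-time, $\beta$ has derivative $\lambda_f\circ h$ along orbits.

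\subsection{Widths}\label{ss.widths}

If $L$ meets $\Fu(z)$, let $u(z,L)$ be the signed distance from $hz$ to $h(L)$ along the strong unstable leaf of $f$, truncated to $[-1,1]$. If that leaf misses $h(L)$, the value is $\pm1$, with the sign of $\bu(z,L)$. By (H2), $u$ is continuous and nondecreasing in $L$, and $\{|u|\le1/2\}$ is compact modulo $\pi_1(M)$. Define $s(z,F)$ symmetrically.

Fix a small $r_0>0$ and put $\cN_h=\{(z,z'):d(hz,hz')\le r_0\}$. This set is compact modulo $\pi_1(M)$, and it lies in $\cP$ by (H3). On $\cN_h$, let $c(z,z')$ be the integral of $\omega$ over the geodesic from $hz$ to $hz'$.

Let $\xi=\exp_{hz}^{-1}(hz')$. Since the bundles are continuous, up to errors $o(|\xi|)$ the numbers $s$ and $u$ are the $E^s$ and $E^u$ components of $\xi$, and $c$ is $\omega(\xi)$. Thus
\begin{equation}\label{e.lin}
|\xi|\asymp|s|+|c|+|u|,\qquad \xi=c\,e_c+O(|s|+|u|)+o(|c|).
\end{equation}
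For the same reason
\begin{equation}\label{e.add}
u(z,z'')=u(z,z')+u(z',z'')+o\big(d(hz,hz')+d(hz,hz'')\big),
\end{equation}
and likewise for $s$ and $c$. Finally,
\begin{equation}\label{e.var}
\tfrac d{dr}\big|_{r=0}\,c(\psi_rz,\psi_rz')=O(|s|+|u|)+o(|c|).
\end{equation}
To see this, note that the two boundary terms of the first variation cancel because $\omega(e_c)=1$. The remaining term is $d\omega(e_c,\xi)+o(|\xi|)$.

The next lemma is the reason for sliding forward.

\begin{lemma}\label{l.back}
There is $K$ with the following property. If $|u(y,L)|\le1/2$ and $y'$ precedes $y$ on its orbit, then the strong unstable leaf of $hy'$ reaches $h(L)$ within length $K$. The symmetric statement holds for $s$ and points following $y$.
\end{lemma}

\begin{proof}
Assume $y'\ne y$. For $L'$ between $\Fs(y)$ and $L$, let $e(L')$ be the point of $\Fu(y)\cap L'$ that $h$ sends to the strong unstable leaf of $hy$. By compactness, $d(e(L'),y)$, $\bu(e(L'),L)$ and $\bu(e(L'),\Fs(y))$ are uniformly bounded.

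Define $e'(L')$ in the same way from $y'$, on the initial interval of leaves for which it exists. Both points depend continuously on $L'$. They never coincide, because $hy$ and $hy'$ lie on different strong unstable leaves. So $e'(L')$ precedes $e(L')$.

Suppose that for some $L'$ it does so by more than a large fixed time. By (A1), $e'(L')$ is then very close to both $\Fs(y)$ and $L$. The strong unstable leaf of $hy'$ therefore joins the corresponding planes within length $1$. Otherwise, this leaf stays at bounded distance from $hy$ until it reaches $h(L)$. Hence it reaches $h(L)$ within bounded length.
\end{proof}

\section{Coarse systems}\label{s.coarse}

This section uses only the flow $\phi$.

\subsection{Definitions}

Consider continuous equivariant functions $S(z,F)$ and $U(z,L)$, with the same domains as $\bs$ and $\bu$. Consider also a continuous invariant function $C$ on an invariant neighborhood $\cN\subset\cP$ of the diagonal which is compact modulo $\pi_1(M)$. Assume that $\Delta=(S,C,U):\cN\to\R^3$ vanishes on the diagonal. Put
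\[
B(z,r)=\{z':(z,z')\in\cN,\ |\Delta(z,z')|_\infty\le r\}.
\]
We always write $R=1/\eps$.

\begin{defi}
The map $\Delta$ is an \emph{$\eps$-geometry} if the following hold for every $z$.
\begin{enumerate}[label=(G\arabic*)]
\item The functions $S(z,\cdot)$ and $U(z,\cdot)$ are nondecreasing and take values below $-R$ and above $R$.
\item If $|S(z,F)|,|U(z,L)|\le R$, then $F\cap L\cap B(z,R)$ is an orbit arc along which $C(z,\cdot)$ increases strictly from $-R$ to $R$. Moreover $B(z,R)$ embeds in $M$.
\item If $z',z''\in B(z,R)$, then $(z',z'')\in\cN$ and
\[
|\Delta(z,z'')-\Delta(z,z')-\Delta(z',z'')|_\infty\le\eps.
\]
\end{enumerate}
\end{defi}

For $0<r\le R$, the ball $B(z,r)$ is thus homeomorphic to a rectangle of orbits times an interval. The map $\Delta(z,\cdot)$ sends it onto $[-r,r]^3$, not necessarily injectively.

\begin{defi}
An \emph{$\eps$-system} with \emph{rates} $1<\mu_\pm<\Lambda_\pm$ consists of an $\eps$-geometry $\Delta$ and a self orbit equivalence $\gamma$ such that:
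\begin{enumerate}[label=(D\arabic*)]
\item If $|U(\gamma z,\gamma L)|\le R$, then $|U(z,L)|\le\Lambda_+^{-1}|U(\gamma z,\gamma L)|+\eps$.

\noindent If $|S(z,F)|\le R$, then $|S(\gamma z,\gamma F)|\le\Lambda_-^{-1}|S(z,F)|+\eps$.
\item For each $z$ there is $\lambda(z)\in[\mu_-^{-1},\mu_+]$ with the following property. If $z'\in B(z,R)$ and $|U(\gamma z,\gamma z')|\le R$, then $(\gamma z,\gamma z')\in\cN$ and $|C(\gamma z,\gamma z')-\lambda(z)C(z,z')|\le\eps$.
\end{enumerate}
In a \emph{path} of systems, $\Delta$ and $\gamma$ vary continuously while $\cN$ and the rates stay fixed.
\end{defi}

By (D1) and (D2), for small $\eps$ the formula
\[
\Delta^\gamma(z,z')=\big(S(z,z'),\,C(z,z'),\,U(\gamma z,\gamma z')\big)
\]
defines a $2\mu_+\eps$-geometry. Write $U^\gamma$ for its last component.

\subsection{Smoothing a geometry}

\begin{defi}
A \emph{$\delta$-smoothing} of $\Delta$ is a closed connected Riemannian 3-manifold $N$, with three orthogonal smooth line fields and a continuous map $\iota:M\to N$, such that:
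\begin{itemize}
\item the curvature of $N$ and the covariant derivatives of the line fields are bounded by $\delta$, the injectivity radius is at least $10/\delta$, and $\iota(M)$ is $\delta$-dense;
\item for each $z\in\mt$ there are normal coordinates $\varphi_z$ at $\iota z$, with axes along the line fields, such that $|\varphi_z(\iota z')-\Delta(z,z')|<\delta$ on $B(z,1/\delta)$;
\item points of $M$ outside the projection of $B(z,1/\delta)$ are sent farther than $1/(2\delta)$ from $\iota z$.
\end{itemize}
\end{defi}

A metric space is \emph{$\alpha$-intrinsic} if any two points are joined by a chain $(x_i)$ with steps shorter than $\alpha$ such that $d(x_i,x_j)+d(x_j,x_k)<d(x_i,x_k)+\alpha$ for $i<j<k$.

\begin{teo}[{\cite[Theorem 1]{FIKLN}}]\label{t.fef}
There is a universal $K$ with the following property. Let $X$ be an $\alpha$-intrinsic metric space of diameter greater than $r$, where $\alpha<r/K$. Suppose each $r$-ball of $X$ is within Gromov--Hausdorff distance $\alpha$ of the $r$-ball of $\R^3$. Then $X$ is $(1+K\alpha/r,K\alpha)$-quasi-isometric to a complete Riemannian 3-manifold with curvature bounded by $K\alpha r^{-3}$ and injectivity radius at least $r/2$.
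\end{teo}

\begin{lemma}\label{l.smooth}
Given $\delta$, if $\eps$ is small then every $\eps$-geometry has a $\delta$-smoothing. For any smoothing with $\delta$ and $\eps$ small, $\iota$ is surjective on fundamental groups.
\end{lemma}

\begin{proof}
Call $(z,z')$ a step if $\Delta(z,z')$ and $\Delta(z',z)$ both have Euclidean norm at most $R/10$. Give it the length $\frac12(|\Delta(z,z')|+|\Delta(z',z)|)+10\eps$. Chains of steps define a metric on $M$, of finite diameter.

The extra $10\eps$ absorbs the error in (G3). Induction along a chain therefore shows that this metric equals $|\Delta|+O(\eps)$ on balls of radius $R/100$. These balls are thus $O(\eps)$-close to Euclidean balls. Subdividing the steps of an almost minimizing chain along straight segments shows that the metric is $O(\eps)$-intrinsic. Theorem \ref{t.fef} gives $N$ and a quasi-isometry $\iota$. We make $\iota$ continuous by taking centers of mass of its values over a fine partition of unity.

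As $\eps\to0$, the correspondence $\Delta(z,z')\mapsto\exp_{\iota z}^{-1}(\iota z')$ is almost isometric on any fixed ball. So it is close to a linear isometry, which gives a frame at $\iota z$. Extend this frame by radial parallel transport. By (G3), these local frames almost agree on overlaps, up to the signs of their vectors. Averaging over a partition of unity at scale one and orthonormalizing gives the line fields.

Finally, a loop in $N$ is followed closely by the image of a closed chain with $z_{i+1}\in B(z_i,1)$. These balls are path connected, so the loop is homotopic to the image of a loop in $M$.
\end{proof}

For the rest of this section the rates are fixed and $\eps\le\delta^2$. The symbol $o(1)$ denotes errors that tend to zero with $\delta$, uniformly over all systems and all balls of a given radius. For $z'$ in a bounded ball about $z$, the change of charts $\varphi_{z'}\varphi_z^{-1}$ is $o(1)$-close in $C^1$ to a translation.

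\subsection{Smoothing maps}

Let $(W,\iota')$ and $(N,\iota)$ be smoothings of two geometries $\Delta'$ and $\Delta$. Let $\cK$ be a fixed compact convex set of diagonal matrices. Assume that for each $z$ there is a $C^1$ map $A_z:\R^3\to\R^3$, with derivative in $\cK$, such that
\begin{equation}\label{e.A}
\Delta(z,z')=A_z(\Delta'(z,z'))+o(1)\quad\text{on bounded $\Delta'$-balls}.
\end{equation}
Call a $C^1$ map $p:W\to N$ \emph{admissible} if $d(p\iota',\iota)=o(1)$ and the derivative of each $\varphi_z\,p\,\varphi_z'^{-1}$ is $o(1)$-close to $\cK$ on the unit cube. In the next two lemmas, the errors in the conclusions depend only on those in the hypotheses.

\begin{lemma}\label{l.glue}
Admissible maps exist, and any two are joined by a path of admissible maps. An admissible local diffeomorphism is a diffeomorphism.
\end{lemma}

\begin{proof}
The local maps $\varphi_z^{-1}A_z\varphi'_z$ agree up to $o(1)$ on overlaps, since each sends $\iota'z'$ close to $\iota z'$. Take their center of mass \cite{Ka} with respect to a partition of unity at scale one, with bounded gradients and multiplicity. Up to $o(1)$, its derivative is a convex combination of their derivatives. So it is admissible.

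The same computation applies to the geodesic homotopy between two admissible maps. An admissible local diffeomorphism is a covering, and it is surjective on fundamental groups because $p\iota'$ is homotopic to $\iota$.
\end{proof}

Our sets $\cK$ will contain singular matrices, because coarse expansion rates have no upper bound. The order on the leaf spaces lets us recover invertibility.

\begin{lemma}\label{l.straight}
Let $\cK=\{\diag(1,\lambda,a):\lambda\in J,\ 0\le a\le a_0\}$, where $J\subset(0,\infty)$ is a compact interval and $a_0>0$. Then admissible diffeomorphisms exist, and any two are joined by a path of admissible diffeomorphisms. The same holds with the first and third coordinates exchanged.
\end{lemma}

\begin{proof}
Let $p$ be admissible. After a $C^1$ approximation we may assume it is smooth. Let $e$ be the unit vector field along the third line field of $N$. The map $TW\to TN/\R e$ induced by $Dp$ is onto. Its kernel is spanned by a unit field $V$ that is $o(1)$-close to the third axis. We pass to a double cover of $W$ if needed to orient $V$, and orient $e$ along $p$ by means of the charts.

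Write $Dp(V)=\kappa e$, so that $-o(1)\le\kappa\le a_0+o(1)$. Denote the flows of $V$ and $e$ by $V_t$ and $e_t$. Put
\[
I(w,t)=\int_0^t\kappa(V_rw)\,dr,\qquad\text{so that}\qquad p(V_tw)=e_{I(w,t)}(p(w)).
\]

\smallskip
\noindent\emph{Step 1: $I(w,t)\ge-o(1)$ for all $t\ge0$, and there is $t_0$ such that $I(w,t)\ge2\lfloor t/t_0\rfloor-1$.}

The first bound is clear for $t\le1$. Suppose $t>1$ and $|I(w,\cdot)|\le3$ on $[0,t]$. Cut this $V$-arc into pieces of lengths between $1$ and $2$. Follow the cut points by points $z_0,\dots,z_m\in\mt$, each in a bounded $\Delta'$-ball about the previous one. Then $U'(z_i,z_{i+1})>0$, so by (G1)
\begin{equation}\label{e.order}
\Fs(z_0)<\Fs(z_1)<\dots<\Fs(z_m).
\end{equation}
By \eqref{e.A}, (G3) and induction, each $z_i$ lies in a bounded $\Delta$-ball about $z_0$. Moreover $\Delta(z_0,z_i)=\varphi_{z_0}(\iota z_i)+o(1)=(0,0,I_i)+o(1)$, where $I_i$ is the value of $I$ at the $i$th cut. Now \eqref{e.order} gives $U(z_0,z_m)\ge0$, so $I(w,t)\ge-o(1)$. Any definite drop of $I$ along an arbitrary arc would occur on a subarc of this kind. This proves the first bound.

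Suppose $I(w,t)\le2$ for all $t\ge0$. The same construction gives an infinite sequence $z_i$ in a compact subset of $\mt$. Choose $i<k$ with $|\Delta'(z_i,z_k)|\le\eps$. Then $U'(z_k,z_{i+1})>0$ by (G3), contradicting \eqref{e.order}. So $I(w,\cdot)$ exceeds $2$, and by compactness it does so within a uniform time $t_0$. Concatenation gives the second bound.

\smallskip
\noindent\emph{Step 2: the correction.} For $0<\alpha<1/t_0$ put
\[
b(w)=\max_{t\ge0}\big(\alpha t-I(V_{-t}w,t)\big).
\]
The maximum is attained with $t\le3t_0$, so $b$ is Lipschitz. If $\alpha$ is small, then $0\le b\le o(1)$. We claim that, for small $\alpha$, at each point $w$ where $b$ is differentiable
\begin{equation}\label{e.b}
\alpha\le\kappa+Vb\le a_0+o(1),\qquad \big|db|_{V^\perp}\big|=o(1).
\end{equation}

If $b(w)=0$, then $db=0$ and $\kappa(w)\ge\alpha$, and the claim holds. Otherwise let $t>0$ be a maximizer and $w_-=V_{-t}w$. Then $I(w_-,t)\le3\alpha t_0$. By Step 1, $p$ maps the whole arc $[w_-,w]$ to within $o(1)$ of $p(w)$.

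Take flow box coordinates $(x,y)\in\R^2\times\R$ for $e$ near $p(w)$, $C^1$-close to the normal coordinates. Take also a small disc through $w_-$ orthogonal to $V$. For $w'$ near $w$, let $w'_-=V_{-t(w')}w'$ be the corresponding point of this disc. The smooth function
\[
w'\longmapsto\alpha\,t(w')-y(p(w'))+y(p(w'_-))
\]
is at most $b$ and equals $b$ at $w$. So its differential at $w$ is $db$. Along $V$ this gives $Vb=\alpha-\kappa$.

For the other directions, note that $x(p(w'_-))=x(p(w'))$, and that $d(x\circ p)|_{V^\perp}$ and its inverse are bounded in terms of $J$. So the derivative of $w'\mapsto w'_-$ is bounded independently of $t$. Since $d(y\circ p)|_{V^\perp}=o(1)$, the last two terms contribute $o(1)$. The first term contributes at most $\alpha$ times a constant depending on $p$ and $t_0$. This proves \eqref{e.b}.

Mollify $b$, keeping \eqref{e.b} with $\alpha/2$ in place of $\alpha$. If we passed to a double cover with involution $j$, replace $b$ by $(b-b\circ j)/2$. This also keeps \eqref{e.b}. Now define
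\[
\hat p(w)=e_{b(w)}(p(w)).
\]
This map is well defined on $W$ and admissible. Its derivative is onto modulo $e$ and sends $V$ to $(\kappa+Vb)e\neq0$. By Lemma \ref{l.glue} it is a diffeomorphism.

\smallskip
\noindent\emph{Step 3: paths.} Join two admissible diffeomorphisms, made smooth, by a smooth path of admissible maps. One choice of $t_0$, $\alpha$ and mollifier works along the whole path, and $b$ depends continuously on the parameter. At the two ends $\kappa$ never vanishes, so it is positive by Step 1. If $\alpha<\min\kappa$ there, then $b=0$ and $\hat p=p$ at both ends.
\end{proof}

\subsection{Realizations}

Put
\begin{align*}
\cK_p&=\{\diag(1,1,a):0\le a\le\Lambda_+^{-1}\},\\
\cK_q&=\{\diag(a',\lambda,1):0\le a'\le\Lambda_-^{-1},\ \mu_-^{-1}\le\lambda\le\mu_+\}.
\end{align*}

\begin{defi}
A \emph{$\delta$-realization} of $(\Delta,\gamma)$ consists of $\delta$-smoothings $(N,\iota)$ of $\Delta$ and $(W,\iota')$ of $\Delta^\gamma$, and of $C^1$ diffeomorphisms $p,q:W\to N$. We require that $d(p\iota',\iota)<\delta$ and $d(q\iota',\iota\gamma)<\delta$. We also require that the derivatives of $\varphi_zp\varphi_z'^{-1}$ and $\varphi_{\gamma z}q\varphi_z'^{-1}$ be $\delta$-close to $\cK_p$ and $\cK_q$ on the unit cube.

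A realization yields the triple $(N,\iota,qp^{-1})$. Two triples $(N_i,\iota_i,g_i)$, $i=0,1$, are \emph{equivalent} if there is a diffeomorphism $H:N_0\to N_1$ such that $H\iota_0$ is homotopic to $\iota_1$ and $Hg_0H^{-1}$ deforms to $g_1$.
\end{defi}

\begin{prop}\label{p.real}
Fix the rates. If $\delta$ is small, and $\eps$ is small in terms of $\delta$, then:
\begin{enumerate}[label=\upshape(\roman*)]
\item every $\eps$-system has a $\delta/2$-realization;
\item in every $\delta$-realization, $qp^{-1}$ is absolutely partially hyperbolic;
\item all $\delta$-realizations of all members of a path of $\eps$-systems yield equivalent triples.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For leaves $L\le L'$ with $|U^\gamma(z,\cdot)|\le R/(8\mu_+)$, conditions (G3) and (D1) give
\[
0\le U(z,L')-U(z,L)\le\Lambda_+^{-1}\big(U^\gamma(z,L')-U^\gamma(z,L)\big)+O(\eps).
\]
Taking the infimum over these leaves, put
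\[
a_z(x)=\inf_L\big\{U(z,L)+\Lambda_+^{-1}\max(0,\,x-U^\gamma(z,L))\big\}.
\]
This function is nondecreasing and $\Lambda_+^{-1}$-Lipschitz, and $U=a_z(U^\gamma)+O(\eps)$. After mollifying $a_z$, we obtain \eqref{e.A} from $\Delta^\gamma$ to $\Delta$ with $\cK=\cK_p$.

The same argument for $S$, together with (D2), gives \eqref{e.A} from $\Delta^\gamma$ to $\Delta(\gamma\,\cdot,\gamma\,\cdot)$ with $\cK=\cK_q$. The latter geometry is smoothed by $(N,\iota\gamma)$. Lemmas \ref{l.smooth} and \ref{l.straight} now give the realization.

(ii) Let $v_1,v_2,v_3$ be the components of a vector along the line fields. Put $Q=v_3^2-v_2^2-v_1^2$ and fix $\nu\in(\mu_+,\Lambda_+)$. For $v\in TW$,
\[
Q(Dq\,v)-\nu^2Q(Dp\,v)=(\nu^2-a'^2)v_1^2+(\nu^2-\lambda^2)v_2^2+(1-\nu^2a^2)v_3^2+o(1)|v|^2,
\]
which is positive definite. Apply the quadratic form criterion for hyperbolicity \cite{Le} to the cocycle $\nu^{-1}D(qp^{-1})$. It gives an invariant line bundle with exponential rates above $\nu$ and an invariant complement with rates below $\nu$. The form $v_3^2+v_2^2-v_1^2$ gives a second gap, at any number in $(\Lambda_-^{-1},\mu_-^{-1})$. Together these are absolute partial hyperbolicity.

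(iii) Consider first two realizations of one system. Lemma \ref{l.glue} with $\cK=\{\mathrm{Id}\}$ identifies the two manifolds $N$, and also the two manifolds $W$. After this identification the two maps $p$ are admissible, and so are the two maps $q$. Join them by Lemma \ref{l.straight}. The computation in (ii) applies along the resulting path, so the triples are equivalent.

In a path of systems, $\Delta$ and $\Delta^\gamma$ vary continuously and uniformly on $\cN$. So a $\delta/2$-realization for one parameter is a $\delta$-realization for all nearby parameters. The equivalence class is therefore locally constant.
\end{proof}

\section{Sliding along the center}\label{s.slide}

\subsection{A time function}

Flowing by $\psi$ preserves center lengths, but the estimate obtained from \eqref{e.var} deteriorates with time. Flowing by $\phi$ is uniform in time, but it is not Lipschitz when seen through $h$. We combine the two. For $\ell>0$, consider the pseudometric
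\[
D_\ell(z,z')=\int_{-\ell}^{\ell}d(h\psi_rz,h\psi_rz')\,dr.
\]
On $\cR$ we use its sum over the two factors. Let $\partial_1,\partial_2$ denote derivatives along $\psi$ in the two variables.

\begin{lemma}\label{l.tau}
There are $\ell>1$ and a continuous invariant function $\tau$ on $\cR$ such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item $\tau(z,z)=0$ and $\tau-\bt$ is bounded;
\item $-\partial_1\tau$ and $\partial_2\tau$ take values in $[e^{-\eta},e^\eta]$;
\item $\tau$, $\partial_1\tau$ and $\partial_2\tau$ are uniformly Lipschitz for $D_\ell$ below some fixed distance.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $D_\ell(z,z')=0$ for all $\ell$. Then $(\psi_rz,\psi_rz')\in\cN_h$ for all $r$, so $\bs$ and $\bu$ stay bounded along the orbit. By (A1) they vanish. So $z,z'$ lie on one orbit, and $z=z'$ by (H1). By compactness, $z$ and $z'$ are therefore as close as we wish once $D_\ell(z,z')$ is small enough and $\ell$ is large enough.

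Since $\bt$ is uniformly continuous, for any $\alpha>0$ there are $\ell$ and $r_1$ such that $\bt$ varies by at most $\alpha$ between points of $\cR$ at $D_{\ell-1}$-distance at most $3r_1$. Put
\[
\tau_0(\zeta)=\inf\big\{\bt(\zeta')+\tfrac{\alpha}{r_1}D_{\ell-1}(\zeta,\zeta'):\ \zeta'\in\cR,\ D_{\ell-1}(\zeta,\zeta')\le3r_1\big\}.
\]
Only competitors within distance $r_1$ matter. So $|\tau_0-\bt|\le\alpha$, and $\tau_0$ is $\alpha/r_1$-Lipschitz at distances up to $r_1$. Replace $\tau_0$ by its antisymmetric part, which has the same properties, and set
\[
\tau(z,z')=\int_0^1\!\!\int_0^1\tau_0(\psi_rz,\psi_{r'}z')\,dr\,dr'.
\]
Then (i) holds. Moreover
\[
\partial_2\tau(z,z')=\int_0^1\big(\tau_0(\psi_rz,\psi_1z')-\tau_0(\psi_rz,z')\big)\,dr,
\]
which is within $2\alpha$ of $\bt(z',\psi_1z')$. A similar formula holds for $\partial_1\tau$. These formulas give (iii), and they give (ii) when $\alpha$ is small.
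\end{proof}

For $t\ge0$, define a trivial self orbit equivalence $\sigma_t$ by $\tau(z,\sigma_tz)=t$. Our path of slides is
\[
\gamma=\gamma_{v,t}=\psi_v\circ\sigma_t\circ\psi_v\circ\beta,\qquad (v,t)\in\big([0,\ell]\times\{0\}\big)\cup\big(\{\ell\}\times[0,\infty)\big).
\]
It starts at $\gamma_{0,0}=\beta$. Each $\gamma$ acts on leaves as $\beta$ does, and $\gamma z$ follows $\beta z$ on its orbit. \emph{All estimates in this section are uniform in $(v,t)$.}

\subsection{One step}

Put $a(z)=\psi_v\beta z$ and $b(z)=\sigma_ta(z)$. We observe the orbit segment $[\beta z,\gamma z]$ through a measured family of maps $\pi$. It consists of $\beta$ and $\gamma$, each with mass one, and of $\psi_r\circ a$ and $\psi_r\circ b$ for $|r|\le v$, with measure $dr$. Every $\pi z$ lies in $[\beta z,\gamma z]$, and the total mass is at most $2+4\ell$. Define
\[
u^*(z,L)=\int u(\pi z,\beta L)\,d\pi,\qquad s^*(z,F)=\int s(\pi z,\beta F)\,d\pi .
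\]
Each integrand has constant sign.

\begin{lemma}\label{l.step}
Let $(z,z')\in\cN_h$, $c=c(z,z')$ and $w=|s^*(z,z')|+|u^*(z,z')|$. As $|c|+w\to0$:
\begin{enumerate}[label=\upshape(\roman*)]
\item $\sup_\pi d(h\pi z,h\pi z')\to0$ and $\int d(h\pi z,h\pi z')\,d\pi=O(|c|+w)$;
\item $c(\gamma z,\gamma z')=\lambda(z)c+O(w)+o(|c|)$, where $\lambda(z)\in[\mu_-^{-1},\mu_+]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to $O(w)+o(|c|)$. Abbreviate $a(z),a(z'),b(z),b(z')$ to $a,a',b,b'$. The functions $s$ and $u$ are uniformly continuous along $\psi$ where their modulus is at most $1/2$. Hence the integrands defining $s^*$ and $u^*$ tend to zero uniformly with $w$.

Since $\beta$ is one of the maps $\pi$, we have $|s(z,z')|+|u(z,z')|=O(w)$. So \eqref{e.lin} gives $c(\beta z,\beta z')\approx c_1$, where $c_1=\lambda_f(hz)c$. By \eqref{e.var} and Gronwall's inequality, the pairs $(\psi_ra,\psi_ra')$ remain in $\cN_h$ for $|r|\le v$, and
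\[
c(\psi_ra,\psi_ra')\approx c_1 .
\]
Together with \eqref{e.lin}, this proves the lemma when $t=0$.

Now let $v=\ell$. The last estimate and \eqref{e.lin} give $D_\ell(\psi_{c_1}a,a')\approx0$. The planes $h\Fs(a')$ and $h\Fu(a')$ both pass close to $hb$. By (H3), the orbit of $a'$ contains a point $b''$ with $hb''$ close to $hb$ and $c(b,b'')=0$. Gronwall's inequality gives $D_\ell(b,b'')=O(w)$. By Lemma \ref{l.tau},
\[
\tau(a',b'')\approx\tau(\psi_{c_1}a,b)\approx t+\partial_1\tau(a,b)\,c_1 .
\]
Also $\partial_2\tau(a',\cdot)=\partial_2\tau(a,b)+o(1)$ near $b''$. Since $\tau(a',b')=t$, we obtain $b'=\psi_{r'}b''$ with
\[
r'\approx\lambda(z)c,\qquad \lambda(z)=-\frac{\partial_1\tau(a,b)}{\partial_2\tau(a,b)}\,\lambda_f(hz).
\]
By \eqref{e.rates}, $\lambda(z)\in[\mu_-^{-1},\mu_+]$. A last use of \eqref{e.var} gives $c(\psi_rb,\psi_rb')\approx\lambda(z)c$ for $|r|\le\ell$. Taking $r=\ell$ proves (ii), and (i) follows from \eqref{e.lin}.
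\end{proof}

\subsection{The geometry of a slide}

Write $z_j=\gamma^jz$, $u_j=u^*(z_j,\gamma^jL)$ and $s_j=s^*(z_j,\gamma^jF)$.

\begin{lemma}\label{l.growth}
Let $n\ge1$. If $|u_{j+n}|\le1/2$, then $|u_j|\le K\nu_+^{-n}$. If $|s_{j-n}|\le1/2$, then $|s_j|\le K\nu_-^{-n}$.
\end{lemma}

\begin{proof}
Let $y\in[\beta z_j,z_{j+1}]$. All slides are forward and $\beta$ preserves the orientation of orbits, so $\beta^ny$ precedes or equals $z_{j+n+1}$. At that point $|u(z_{j+n+1},\gamma^{j+n+1}L)|\le|u_{j+n}|\le1/2$. Lemma \ref{l.back} gives a strong unstable arc of length at most $K$ from $h\beta^ny=f^nhy$ to $h(\gamma^{j+n+1}L)$. Apply $f^{-n}$ and integrate over $y=\pi z_j$.

For the second statement, use in the same way that $\beta^{-n}y$ follows or equals $\beta z_{j-n}$.
\end{proof}

For small $\rho>0$ choose integers $n_\pm=n_\pm(\rho)$ such that
\begin{equation}\label{e.scale}
\rho\,\Lambda_\pm^{n_\pm}\to0\quad\text{and}\quad\rho\,\nu_\pm^{n_\pm}\to\infty\qquad\text{as }\rho\to0 .
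\end{equation}
This is possible because $\Lambda_\pm<\nu_\pm$. With $\cN=\cN_h$, define $\Delta_{v,t}=(S,C,U)$ by
\begin{equation}\label{e.geom}
S=\frac1\rho\sum_{j=0}^{n_-}\Lambda_-^{-j}s_{-1-j},\qquad C=\frac c\rho,\qquad U=\frac1\rho\sum_{j=0}^{n_+}\Lambda_+^{-j}u_j .
\end{equation}

\begin{prop}\label{p.slide}
Given $\eps$, if $\rho$ is small then $(\Delta_{v,t},\gamma_{v,t})$ is a path of $\eps$-systems with rates $\mu_\pm,\Lambda_\pm$, over the whole range of $(v,t)$.
\end{prop}

\begin{proof}
Fix $R$ and let $\rho\to0$. All terms of $U$ have the same sign. So $|U|\le R$ gives $|u_j|\le R\rho\Lambda_+^j=o(1)$ for $0\le j\le n_+$, and similarly for $S$. By Lemma \ref{l.growth} and \eqref{e.scale},
\begin{equation}\label{e.neg}
|U|\le R\ \Longrightarrow\ \sup_{j\le0}|u_j|=o(\rho),\qquad
|S|\le R\ \Longrightarrow\ \sup_{j\ge-1}|s_j|=o(\rho).
\end{equation}

Condition (G1) holds because $s$ and $u$ are monotone and reach $\pm1$. If $|S|,|U|\le R$, then by \eqref{e.neg} the planes $h(F)$ and $h(L)$ pass within $o(\rho)$ of $hz$. Near $hz$ they meet in a single center arc, along which $c$ has derivative $1+o(1)$. With (H1), (H3) and \eqref{e.lin}, this gives (G2).

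For (G3), let $z'\in B(z,R)$ and put $c_j=c(z_j,z'_j)$. Fix $\mu\in(\mu_+,\Lambda_+)$. By induction, Lemma \ref{l.step} applies for $0\le j\le n_+$ and gives
\begin{equation}\label{e.rec}
|c_{j+1}|\le\mu|c_j|+K(|s_j|+|u_j|).
\end{equation}
Indeed, these inequalities yield $|c_j|=O(\rho\Lambda_+^j)=o(1)$, so the induction continues. Now multiply \eqref{e.rec} by $\Lambda_+^{-j}$ and sum. Using \eqref{e.neg}, we get $\sum_j\Lambda_+^{-j}|c_j|=O(\rho)$. By Lemma \ref{l.step}(i),
\begin{equation}\label{e.sum}
\sum_{j=0}^{n_+}\Lambda_+^{-j}\int d(h\pi z_j,h\pi z'_j)\,d\pi=O(\rho),
\end{equation}
and all the distances in this sum are uniformly $o(1)$. The same holds for a second point $z''\in B(z,R)$. Summing \eqref{e.add} now shows that $U$ is additive up to $o(1)$.

The argument for $S$ is the same with time reversed. Lemma \ref{l.step} applies to $\gamma^{-1}$ by going through its factors in the opposite order, and the center multiplier is then at most $\mu_-<\Lambda_-$. Additivity of $C$ follows directly from \eqref{e.add}.

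Shifting indices in \eqref{e.geom} gives
\[
|U(z,L)|\le\Lambda_+^{-1}|U(\gamma z,\gamma L)|+\frac{|u_0|}\rho,\qquad
|S(\gamma z,\gamma F)|\le\Lambda_-^{-1}|S(z,F)|+\frac{|s_0|}\rho .
\]
Under the hypotheses of (D1), the last terms are $o(1)$ by \eqref{e.neg}. Under those of (D2), we have $|s_0|+|u_0|=o(\rho)$, and Lemma \ref{l.step}(ii) gives the conclusion. Continuity in $(v,t)$ is clear from the formulas.
\end{proof}

\subsection{The beginning of the path}

\begin{prop}\label{p.start}
Given $\delta$, if $\rho$ is small then $(\Delta_{0,0},\beta)$ has a $\delta$-realization whose triple is equivalent to $(M,h,f)$.
\end{prop}

\begin{proof}
Write $\Delta=\Delta_{0,0}$. Here the family of maps $\pi$ reduces to $\beta$ with mass two. For $x$ near $hz$, define $\Phi_z(x)\in\R^3$ by the formulas \eqref{e.geom}, replacing $s,c,u$ by their linear approximations from \S\ref{ss.widths}, evaluated on the vectors $\exp^{-1}_{f^jhz}(f^jx)$. The map $\Phi_z$ is $C^1$. By \eqref{e.sum} and its stable counterpart,
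\[
\Phi_z(hz')=\Delta(z,z')+o(1)\quad\text{on bounded balls}.
\]
Since $\Delta$ vanishes on pairs in one fiber of $h$, (G3) shows that $h(B(z,r+1))$ is a neighborhood of $h(B(z,r))$.

Put
\[
Z_s=2\sum_{j=0}^{n_-}\Lambda_-^{-j}\|Df^{-j}|_{E^s}\|,\qquad Z_u=2\sum_{j=0}^{n_+}\Lambda_+^{-j}\|Df^{j+1}|_{E^u}\|.
\]
Both tend to infinity uniformly as $\rho\to0$. Let $e_s,e_u$ be unit vectors in $E^s,E^u$. We claim that $D\Phi_z=\mathrm{Id}+o(1)$ in the frame $\rho\,(e_s/Z_s,\ e_c,\ e_u/Z_u)$.

All relevant iterates $f^jx$ are $o(1)$-close to $f^jhz$. So the third component has derivative $\rho^{-1}Z_u(1+o(1))$ along $e_u$. Along a unit vector of $E^{cs}$ its derivative is at most $o(1)\,\rho^{-1}\sum_j(\mu_+/\Lambda_+)^j$. The first component is symmetric. The second has differential $\rho^{-1}(\omega+o(1))$. This proves the claim.

Let $(N,\iota)$ be a smoothing of $\Delta$ whose errors tend to zero with $\rho$. Average the maps $\varphi_z^{-1}\Phi_z$ as in Lemma \ref{l.glue}, using bump functions of $\Phi_z$. We obtain a $C^1$ map $k:M\to N$ with $d(kh,\iota)=o(1)$ and $Dk=\mathrm{Id}+o(1)$ in the above frame. It is a covering that is surjective on fundamental groups, hence a diffeomorphism.

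Repeat the construction for $\Delta^\beta$, taking as third component that of $\Phi_{\beta z}\circ f$. This gives $k':M\to W$ with the same properties, where $Z_u$ is replaced by $Z_u'=\|Df|_{E^u}\|\,Z_u\circ f$. Termwise comparison gives
\[
Z_u'\ge\nu_+Z_u,\qquad \|Df|_{E^s}\|\,Z_s\circ f\le\nu_-^{-1}Z_s .
\]
So $p=k\,k'^{-1}$ and $q=k\,f\,k'^{-1}$ have derivatives $o(1)$-close to $\cK_p$ and $\cK_q$. They form a realization, and $qp^{-1}=kfk^{-1}$.
\end{proof}

\section{Long slides and the geometry of the flow}\label{s.anosov}

In this section $\eps$ is given. We choose $\rho$ small, then a number $\theta$ large, and then $T$ large. A quantity is \emph{negligible} if the last two choices make it smaller than any prescribed positive function of $\rho$. The symbol $o(1)$ still refers to $\rho\to0$.

\subsection{Changing the transverse coordinates}

Let $\gamma=\gamma_{\ell,T}$, so that $\gamma z=\phi_{T+O(1)}\beta z$. Write $\Delta_{\ell,T}=(S^0,C,U^0)$, and put
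\[
\Delta^f=(\theta\bs,\ c/\rho,\ \theta\bu).
\]

\begin{prop}\label{p.trade}
The systems $(\Delta_{\ell,T},\gamma)$ and $(\Delta^f,\gamma)$ are joined by a path of $\eps$-systems with rates $\mu_\pm,\Lambda_\pm$.
\end{prop}

\begin{proof}
We keep $\gamma$ and $C$ fixed. The \emph{itinerary} of $z$ consists of the point $z$ followed by the segments $[\beta z_j,z_{j+1}]$, $j\ge0$. At each of its points we measure $\bu$ to the corresponding iterate of a leaf $L$. Put
\[
P_{j,r}(z,L)=\bu(\phi_r\beta z_j,\ \beta^{j+1}L),\qquad 0\le j\le n_+,\quad 0\le r\le T':=T-1/\rho .
\]

We define a path of functions $P$ that travels backwards along the itinerary. Start at $P_{n_+,T'}$ and decrease $r$ to $0$. Interpolate linearly from $P_{j,0}$ to $P_{j-1,T'}$, decrease $r$ again, and so on. Finally interpolate linearly from $P_{0,0}$ to $\bu$. The two ends of each linear interpolation are measured at points related by $\beta$ and by a flow time bounded independently of $T$. By (A1), one of them is bounded, or small, if and only if the other is.

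The path of functions $U$ has three parts. With $P=P_{n_+,T'}$, it goes linearly from $U^0$ to $U^0+\theta P$, and then linearly to $\theta P$. After that it equals $\theta P$, with $P$ following the path above. Deform $S$ in the same way, using the functions $\bs(\phi_{-r}z_{-j},\beta^{-j}F)$ for $0\le j\le n_-$.

The numbers $n_\pm$ do not depend on $\theta$ or $T$. So (A1) gives the following facts and their stable counterparts.
\begin{enumerate}[label=(\alph*)]
\item If $\theta|P|\le R$, then $\bu$ is negligible on the itinerary up to the points where $P$ is measured. When $P=P_{n_+,T'}$ this extends up to $z_{n_++1}$, so $U^0$ is negligible.
\item If $|U^0|\le R$, then $|\bu|\le K$ at $z_{n_++1}$. Hence $P_{n_+,T'}=o(1)$, and $\bu$ is negligible on the itinerary up to $\beta z_{n_+}$.
\item If $|U(\gamma z,\gamma L)|\le R$, then $\theta P(z,L)$ is negligible.
\end{enumerate}
To check (c), note that by (a) or (b) the value of $\bu$ is bounded at $\phi_r\beta z_{j+1}$. To reach $\phi_r\beta z_j$ from there, we flow back for time $r$, apply $\beta^{-1}$, and flow back for time $T-r+O(1)$. One of these two times is at least $T/2-O(1)$, and $T$ is chosen after $\theta$. The case $P=\bu$ is the same with a single flow segment.

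We now verify the axioms. Condition (G1) is clear. If $|S|,|U|\le R$, then $\bs$ and $\bu$ are negligible at $z$. By (A1), the conclusions of \eqref{e.neg} therefore still hold for the indices used in \S\ref{s.slide}. So (G2) and (D2) follow as in Proposition \ref{p.slide}.

Whenever $U^0$ occurs in $U$, the bound $|U|\le R$ implies $|U^0|\le R$, either directly or by (a). So the proof of Proposition \ref{p.slide} gives (G3) and (D1) for that term. For the term $\theta P$, condition (D1) follows from (c).

It remains to prove that $\theta P$ is additive. Let $z'\in B(z,R)$, and let $P_{j,r}$ occur in $P$. By (a) and (b), $s_i$ and $u_i$ are negligible for $0\le i<j$. So \eqref{e.rec} gives $|c_j|=O(\rho\Lambda_+^j)=o(1)$. Thus $hz_j'$ is $o(1)$-close to $hz_j$, while $\bs(z_j,z_j')$ and $\bu(z_j,z_j')$ are negligible. Since $h$ is injective on orbits, compactness gives $d(z_j,z'_j)=o(1)$.

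Also $P_{j,r}(z,z')=o(1)$. By (A3), the points $\phi_r\beta z_j$ and $\phi_r\beta z'_j$ are therefore $o(1)$-close. The same holds for a second point $z''\in B(z,R)$. By (A2), $\theta P$ is additive up to $o(1)$.
\end{proof}

\subsection{Comparing two diffeomorphisms}

Let $g$ be another absolutely partially hyperbolic diffeomorphism with the same model. Carry out the preceding constructions for $g$, with the same $\rho,\theta,T$. The two flows differ by a smooth time change. We choose the lifts of $\beta^f$ and $\beta^g$ so that they act in the same way on orbits. We obtain systems $(\Delta^f,\gamma^f)$ and $(\Delta^g,\gamma^g)$.

\begin{prop}\label{p.join}
There is $K_0$, independent of $\eps,\rho,\theta,T$, with the following property. For any fixed $\Lambda>K_0$, and with $\rho,\theta,T$ chosen as above, these two systems are joined by a path of $\eps$-systems with rates $\mu_\pm=K_0$ and $\Lambda_\pm=\Lambda$. Along this path the left-hand sides in \textup{(D1)} are negligible.
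\end{prop}

\begin{proof}
The balls of both geometries have diameter $O(R\rho)$ in $\mt$. So we can replace both domains $\cN$ by one small neighborhood of the diagonal without changing the balls.

On pairs $(z,y)$ with $y$ in the orbit of $\beta z$, put
\[
G^f(z,y)=\tau(\psi_\ell\beta^fz,\ \psi_{-\ell}\,y),
\]
using the objects associated with $f$. Define $G^g$ in the same way. Then $G^f(z,\gamma^fz)=T$ and $G^g(z,\gamma^gz)=T$. For $\sigma\in[0,1]$ put
\[
G=(1-\sigma)G^f+\sigma G^g,\qquad \Delta=(1-\sigma)\Delta^f+\sigma\Delta^g ,
\]
and define $\gamma$ by $G(z,\gamma z)=T$.

Take derivatives along one of the two smooth flows, denoted by $\phi$. By Lemma \ref{l.tau}, the functions $G$, $\partial_1G$ and $\partial_2G$ are uniformly continuous, and $-\partial_1G,\partial_2G\in[1/K,K]$. So $\gamma$ is a self orbit equivalence depending continuously on $\sigma$, and $\gamma z=\phi_r\beta z$ with $r\ge T/K-K$. By (A1), the left-hand sides in (D1) are negligible.

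If $|S|,|U|\le R$, the corresponding orbit passes at negligible distance from $z$. Hence every $z'\in B(z,R)$ is at negligible distance from some $\phi_rz$ with $r=O(\rho)$. Moreover
\[
C(z,z')=m(z)\,r/\rho+o(1),
\]
where $m$ is the corresponding convex combination of the speeds of $h^f$ and $h^g$. The function $m$ is continuous and positive, and the derivative of $C(z,\cdot)$ along orbits in the ball is $(m(z)+o(1))/\rho$. With (A2), this gives (G1)--(G3).

Suppose also that $|U(\gamma z,\gamma z')|\le R$. Then the orbit of $\gamma z'$ contains a point $y$ at negligible distance from $\gamma z$. By uniform continuity,
\[
G(z',y)=G(\phi_rz,\gamma z)+o(\rho)=T+r\,\partial_1G(z,\gamma z)+o(\rho).
\]
Solving $G(z',\gamma z')=T$ gives (D2), with
\[
\lambda(z)=-\frac{\partial_1G(z,\gamma z)}{\partial_2G(z,\gamma z)}\cdot\frac{m(\gamma z)}{m(z)} .
\]
This number lies in a fixed interval $[1/K_0,K_0]$.
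\end{proof}

\section{Proof of Theorems A and B}\label{s.proofs}

\begin{proof}[Proof of Theorem \ref{B}]
Enlarge $K_0$ so that it exceeds all the rates chosen for $f$ and $g$, and use $\Lambda=2K_0$ in Proposition \ref{p.join}. Propositions \ref{p.slide}, \ref{p.trade} and \ref{p.join} give three paths of $\eps$-systems:
\[
(\Delta^f_{0,0},\beta^f)\ \leadsto\ (\Delta^f,\gamma^f)\ \leadsto\ (\Delta^g,\gamma^g)\ \leadsto\ (\Delta^g_{0,0},\beta^g).
\]

The rates change at the two junctions. At $(\Delta^f,\gamma^f)$ the left-hand sides in (D1) are negligible. So this is also a system with the center rates $\mu_\pm$ of $f$ and with $\Lambda_\pm=2K_0$. A realization for these rates is a realization for both adjacent paths. The same applies to $g$.

Only five sets of rates occur, and they depend only on $f$ and $g$. Choose $\delta$ and $\eps$ so that Proposition \ref{p.real} holds for all five. Then choose $\rho$, $\theta$ and $T$. By Propositions \ref{p.real} and \ref{p.start}, the triples $(M,h^f,f)$ and $(M,h^g,g)$ are equivalent. So there is a diffeomorphism $H$ of $M$ such that $HfH^{-1}$ deforms to $g$ and $Hh^f$ is homotopic to $h^g$. In particular $H$ is homotopic to the identity.

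Since $M$ carries an Anosov flow, it is covered by $\R^3$. By geometrization it is Haken, Seifert fibered or hyperbolic. In each case a diffeomorphism homotopic to the identity is isotopic to it \cite{Wa,Sc,BO,GMT}. Conjugating $f$ along such an isotopy deforms it to $HfH^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By \cite[Theorem B]{FP1}, in the strong form recorded in the introduction of that paper, $f$ and $g$ are strong collapsed Anosov flows. Their flows are transitive because $M$ is atoroidal. So they have models by \cite{Sh}. If they have a common model, Theorem \ref{B} applies.

Conversely, suppose $f$ deforms to $g$. By \cite[Theorem C]{BFP}, the invariant branching foliations of $f$ continue along the path. The center leaf space stays equivariantly identified with the orbit space of $\phi$, and the action on it stays that of $\beta$. On a hyperbolic manifold the invariant branching foliations are unique \cite[\S11.5]{FP1}. So the continued foliations are those given by the collapsing map of $g$. The resulting equivariant identification of orbit spaces is induced by an orbit equivalence homotopic to the identity \cite{Ba}. Hence $(\phi,[\beta])$ is a model of $g$.
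\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If $\beta$ is trivial, then $\phi_1$ and all positive iterates of $f$ have the model $(\phi,[\mathrm{id}])$. This gives (i).

In the situation of (ii), the appendix to \cite{BM} gives a smooth approximation $k$ of $\beta$ such that $\phi$ is $k$-transverse to itself and, for large $t$, the map $\phi_t\circ k\circ\phi_t$ has the model $(\phi,[\beta])$. This map is absolutely partially hyperbolic by \cite[Proposition 2.4]{BGHP}. Theorem \ref{B} concludes the proof.
\end{proof}

\section{Further remarks}\label{s.further}

Bowden and Colin \cite{BC} prove that a closed hyperbolic 3-manifold carries finitely many Anosov flows up to orbit equivalence isotopic to the identity. By Corollary \ref{C}, its absolutely partially hyperbolic discretized Anosov flows therefore fall into finitely many deformation classes.

We have not proved the pointwise version of Theorem \ref{A}. The difficulty lies in Lemma \ref{l.growth}, which bounds widths using the expansion along an orbit of $f$, while the center derivative is accumulated along an orbit of $\gamma$. These orbits visit the same center curves at different places, and pointwise domination does not compare them.

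The converse part of Theorem \ref{A} applies to pointwise paths as well. So, on a hyperbolic 3-manifold, two absolutely partially hyperbolic diffeomorphisms joined by a pointwise partially hyperbolic path are also joined by an absolute one. The pointwise version of Theorem \ref{A} would follow if every connected component of the pointwise class contained an absolutely partially hyperbolic diffeomorphism. We leave this question open.

\end{document}
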